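\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Holomorphic one-forms and symplectic topology]{Zeros of holomorphic one-forms and symplectic topology of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Recent counterexamples to a conjecture of Kotschick show that a holomorphic one-form on a compact K\"ahler manifold can have zeros which are topologically removable.
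We prove that they are never symplectically removable: a holomorphic one-form has no zeros if and only if it is cohomologous to a closed form whose real and imaginary parts have positive Poisson bracket.
We deduce that, in every dimension, the existence of a holomorphic one-form without zeros is invariant under K\"ahler deformations.
\end{abstract}

\maketitle

\section{Introduction}

Kotschick's conjecture \cite{Ko} compares two properties of a compact K\"ahler manifold $X$:
\begin{enumerate}[(A)]
\item some holomorphic one-form on $X$ vanishes nowhere;
\item some real closed one-form on $X$ vanishes nowhere; by \cite{Ti}, this means that $X$ fibres smoothly over the circle.
\end{enumerate}
Schreieder \cite{Sch} proved that (A) and (B) are equivalent for surfaces.
He also raised the possibility that the homotopy type of $X$ and the de Rham class of a given holomorphic one-form $\omega$ decide whether $\omega$ has zeros.
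The equivalence holds for threefolds \cite{HS,Pi}, and there are partial results in higher dimensions \cite{DHL,SY}.
In general it is false.
Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW1} constructed a projective fivefold whose Albanese map, onto an elliptic curve, has critical points and is nevertheless homotopic to a $C^\infty$-fibre bundle; see also \cite{CKSW2}.
The same construction disproves the smoothness conjecture of Fern\'andez de Bobadilla and Koll\'ar \cite{FK}.

We show that the expected picture is restored if one remembers the symplectic form.
Let $(X,\kappa)$ be a symplectic manifold of real dimension $2n$.
We call a complex valued one-form $\eta$ \emph{positive} at a point if
$$
i\,\eta\wedge\overline\eta\wedge\kappa^{n-1}
$$
is a positive multiple of $\kappa^n$ at that point.
In other words, the Poisson bracket of $\operatorname{Re}\eta$ and $\operatorname{Im}\eta$ is positive there.
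This notion does not involve a complex structure.
On a K\"ahler manifold, a holomorphic one-form is positive precisely where it does not vanish.

\begin{theorem}\label{thm:main}
Let $(X,\kappa)$ be a compact K\"ahler manifold.
A holomorphic one-form $\omega$ on $X$ has no zeros if and only if its class in $H^1(X,\C)$ contains a closed one-form that is positive everywhere.
\end{theorem}

Thus the symplectic manifold $(X,\kappa)$ and the class $[\omega]$ decide whether $\omega$ has zeros.
There is no assumption on the dimension, the fundamental group, the Albanese torus or the rational curves of $X$.
We also obtain symplectic versions of the two conjectures mentioned above, in a range that includes the fivefold of \cite{CKSW1}.

\begin{corollary}\label{cor:bundle}
Let $(X,\kappa)$ be a compact connected K\"ahler manifold.
\begin{enumerate}[(1)]
\item If $b_1(X)=2$, then (A) holds if and only if $X$ is a $C^\infty$-fibre bundle over $S^1\times S^1$ with symplectic fibres.\label{item:b1}
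\item A holomorphic map from $X$ to a compact Riemann surface of positive genus is a submersion if and only if it is homotopic to a $C^\infty$-fibre bundle with symplectic fibres.\label{item:curve}
\end{enumerate}
\end{corollary}

Condition (A) is open in families of K\"ahler manifolds.
Kotschick's conjecture would have implied that it is also closed.
Our second theorem shows that this consequence is true.

\begin{theorem}\label{thm:deformation}
Let $\mathcal X\to S$ be a proper holomorphic submersion over a connected complex manifold, whose fibres are connected and K\"ahler.
If one fibre has a holomorphic one-form without zeros, then so does every fibre.
\end{theorem}

For projective families one can say more.

\begin{theorem}\label{thm:projective}
Let $\mathcal X\to S$ and $\mathcal Y\to S$ be smooth projective morphisms with connected fibres over a smooth connected complex algebraic curve.
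\begin{enumerate}[(1)]
\item Let $g:\mathcal X\to\mathcal Y$ be a morphism over $S$. If $g_s:X_s\to Y_s$ is smooth for one $s\in S$, then it is smooth for all $s\in S$.\label{item:smooth}
\item The maximal number of pointwise linearly independent holomorphic one-forms on $X_s$ does not depend on $s$.\label{item:number}
\end{enumerate}
\end{theorem}

We deduce Theorem \ref{thm:projective} from a description of the critical covectors of a projective morphism.
That description is stated by Migliorini and Shende \cite{MS}; Remark \ref{rem:MS} explains why we include a proof.

All of the above rests on the following symplectic version of Rouch\'e's theorem.

\begin{theorem}\label{thm:Rouche}
Let $(W,\kappa)$ be a symplectic manifold and let $\pi:W\to\Delta_R$ be a proper $C^\infty$-map to the open disc of radius $0<R\leq\infty$, with $d\pi$ positive everywhere.
Let $f:W\to\C$ be a $C^\infty$-function with
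$$
|f-\pi|<|\pi|
$$
outside a compact set.
Let $Z$ be the set of zeros of $f$ at which $df$ is not positive.
Assume that a neighbourhood of $Z$ has a complex structure for which $\kappa$ is K\"ahler and $f$ is holomorphic.
Then $Z$ is empty.
\end{theorem}

\begin{example}
The fivefold of \cite{CKSW1} has $b_1=2$ and is a $C^\infty$-fibre bundle over $S^1\times S^1$.
By Corollary \ref{cor:bundle}, there is no such bundle structure whose fibres are symplectic for a K\"ahler form.
By Theorem \ref{thm:deformation}, the zeros of its holomorphic one-forms cannot be removed by a K\"ahler deformation either.
\end{example}

\begin{remark}
By rational approximation, (A) always implies that $X$ fibres over $S^1\times S^1$ with symplectic fibres.
We do not prove the converse for $b_1(X)>2$, because the positive form in Theorem \ref{thm:main} has to be cohomologous to a holomorphic one.
\end{remark}

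\subsection*{Why Gromov--Witten invariants?}
The vanishing cycles of the examples in \cite{CKSW1} have no global cohomology, so a different obstruction is needed.
In Theorem \ref{thm:Rouche}, a large part of $W$ embeds into $F\times S^2$, where $F$ is the fibre of $\pi$.
A pseudo-holomorphic section has intersection number one with $f^{-1}(0)$, and so it should miss $Z$.
On the other hand, there is a stable section through every point.
The difficulty is that a stable section can reach $Z$ along rational curves in $f^{-1}(0)$.
We resolve the singularities of $f^{-1}(0)$ and show that, whatever these curves contribute, the count of sections defines a degenerate pairing on $H^\ast(F)$.
This is impossible for $F\times S^2$.

The nondegeneracy of section counts goes back to Seidel \cite{Se}, see also \cite{Mc}; Pieloch \cite{Pie} used related ideas to find sections of algebraic families.
That components over the critical locus have multiplicity at least two is also the basis of A'Campo's theorem \cite{AC}, and McLean \cite{ML} related such multiplicities to Floer theory for isolated singularities.
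Our comparison of absolute and relative invariants adapts the method of Maulik--Pandharipande \cite{MP} and Hu--Li--Ruan \cite{HLR}.
The facts on Gromov--Witten invariants that we quote, including the symplectic degeneration formula, are listed in Section \ref{subsec:GW}.

\subsection*{Notation}
Cohomology has rational coefficients unless stated otherwise.
A class in $H^\ast(N)$ is supported on a closed set $K$ if it lifts to $H^\ast(N,N\setminus K)$.
The Gysin map of a submanifold $Y$ is denoted by $\iota_{Y\ast}$ or $\iota_\ast$.
A \emph{hypersurface} in a symplectic manifold is a compact connected symplectic submanifold of real codimension two, without boundary.

A form $\eta$ is positive at $x$ if and only if $\eta_x:T_xX\to\C$ is onto, has symplectic kernel, and the symplectic orientations of $T_xX$ and of the kernel induce the standard orientation of $\C$.
In particular, $\eta$ is positive at $x$ if $\eta_x$ is nonzero and complex linear for some complex structure tamed by $\kappa$.

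\section{Hypersurfaces in blow-ups of \texorpdfstring{$F\times S^2$}{F x S2}}\label{sec:GW}

Let $(F,\kappa_F)$ be a closed connected symplectic manifold, and put $M_0:=F\times S^2$ and $G:=F\times\{\infty\}$.
Let $\Omega_0$ be a symplectic form on $M_0$ that restricts to $\kappa_F$ on $G$, has class $[\kappa_F]+c[G]$ for some $c\in\R$, and can be joined to a product form by a path of symplectic forms.
Let
$$
M_r\xrightarrow{p_r}M_{r-1}\longrightarrow\dots\xrightarrow{p_1}M_0
$$
be a sequence of small symplectic blow-ups along closed connected centres of real codimension at least four, performed away from $G$.
Let $E_j\subset M_j$ be the exceptional divisor of $p_j$.
The symplectic form of $M_j$ has class $[\Omega_j]=p_j^\ast[\Omega_{j-1}]-\epsilon_j[E_j]$ with $\epsilon_j>0$.

\begin{proposition}\label{prop:key}
Assume $r\geq1$.
Then there are no hypersurfaces $D_0,\dots,D_r\subset M_r\setminus G$ with the following properties.
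\begin{enumerate}[(a)]
\item For $j\geq1$, the map $M_r\to M_j$ restricts to a map $D_j\to E_j$ of degree one.\label{item:a}
\item $[G]=[D_0]+\sum_{j=1}^rm_j[D_j]$ for some integers $m_j\geq2$.\label{item:b}
\end{enumerate}
\end{proposition}

The proof occupies this section.

\subsection{Preliminaries}\label{subsec:GW}
Let $(N,\Omega)$ be a closed symplectic manifold, $D\subset N$ a hypersurface and $\beta\in H_2(N,\Z)$.
An \emph{insertion} is a symbol $\tau_a(\gamma)$ with $a\geq0$ and $\gamma\in H^\ast(N)$.
It is \emph{primary} if $a=0$, and is then written $\gamma$.
For a list $L$ of insertions, we denote by
$$
\langle L\rangle_\beta\qquad\text{and}\qquad\langle L\mid(\mu_1,\delta_1),\dots,(\mu_l,\delta_l)\rangle^{N,D}_\beta
$$
the connected genus zero Gromov--Witten invariants of $N$ and of the pair $(N,D)$.
Here $\delta_i\in H^\ast(D)$, and the contact orders $\mu_i\geq1$ add up to $D\cdot\beta$.
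Unstable invariants are zero, and $\pm$ stands for a sign that comes from permuting odd classes.
We use the following known facts; see \cite{FO,LT,Hi} for the absolute theory and \cite{LR,IP,HLR} for the relative theory.

\smallskip\noindent\textbf{(GW1)}
The invariants are unchanged under deformations of the symplectic structure of $N$ or $(N,D)$.
They can be computed with any tame almost complex structure $J$, taken in standard form near $D$ in the relative case.
If an invariant is nonzero and its $i$-th insertion is supported on $K_i$, then $\beta$ is represented by a connected $J$-holomorphic curve of genus zero in $N$ which meets each $K_i$, and which meets $D$ if $l>0$.
By Gromov compactness, only finitely many classes of bounded area are represented by such curves.

\smallskip\noindent\textbf{(GW2)}
A primary invariant of class zero vanishes unless it has three insertions, in which case it is their intersection number.
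If $\beta\neq0$ and $x\in H^2(N)$ has zero product with all classes occurring in $L$, then $\langle x,L\rangle_\beta=(x\cdot\beta)\langle L\rangle_\beta$ by the divisor equation.
For dual bases $e_\nu,e^\nu$ of $H^\ast(N)$, put
$$
\langle x,y\,\|\,Q\,;L\rangle_\beta:=\sum_{\beta_1+\beta_2=\beta}\ \sum_{L=L_1\sqcup L_2}\ \sum_\nu\pm\langle x,y,L_1,e_\nu\rangle_{\beta_1}\langle e^\nu,Q,L_2\rangle_{\beta_2}.
$$
The topological recursion relation and the WDVV equation say
\begin{align}
\langle x,y,\tau_{a+1}(z),L\rangle_\beta&=\langle x,y\,\|\,\tau_a(z)\,;L\rangle_\beta,\label{eq:TRR}\\
\langle x,y\,\|\,z,w\,;L\rangle_\beta&=\pm\langle x,w\,\|\,z,y\,;L\rangle_\beta.\label{eq:WDVV}
\end{align}

\smallskip\noindent\textbf{(GW3)}
Let $Y\subset N$ be a closed connected symplectic submanifold with normal bundle $\mathcal N$, and let $p:N'\to N$ be a small blow-up along $Y$ with exceptional divisor $E$.
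If $Y$ is a hypersurface, then $(N',E)=(N,Y)$.
The bundle $q:P=\CP(\mathcal N\oplus\C)\to Y$ contains $Y$ as zero section and $E$ as divisor at infinity.
The degeneration formula writes
$$
\langle\gamma_1,\dots,\gamma_k,\tau_{a_1}(\iota_{Y\ast}\delta_1),\dots,\tau_{a_h}(\iota_{Y\ast}\delta_h)\rangle_\beta
$$
as a sum over trees $\Gamma$ of the following kind.
Each vertex belongs to $N'$ or to $P$ and carries a curve class, and the images of these classes in $H_2(N,\Z)$ add up to $\beta$.
Each edge $e$ joins an $N'$-vertex to a $P$-vertex and carries a contact order $\mu_e$.
Each $\gamma_i$ is placed on one vertex, as $p^\ast\gamma_i$ or as $q^\ast(\gamma_i|_Y)$.
Each $\tau_{a_i}(\iota_{Y\ast}\delta_i)$ is placed on one $P$-vertex, using the zero section.
The contribution of $\Gamma$ is $\pm\prod\mu_e/|\Aut\Gamma|$ times the product of the invariants of $(N',E)$ and $(P,E)$ at the vertices, with the K\"unneth decomposition of the diagonal of $E$ inserted at each edge.
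For a given bound on $\Omega(\beta)$, only finitely many trees contribute.

\smallskip\noindent\textbf{(GW4)}
Suppose that $Y$ is a hypersurface.
The invariants of $(P,E)$ can be computed with $q$ pseudo-holomorphic.
So a class $\beta$ with a nonzero invariant either satisfies $\Omega(q_\ast\beta)>0$ or is a multiple of the fibre.
In the second case the invariants are computed fibrewise \cite{MP,HLR}.
With one contact point, they have the form
$$
\langle\tau_{a_1}(\iota_\ast\delta_1),\dots,\tau_{a_h}(\iota_\ast\delta_h)\mid(m,\delta)\rangle^{P,E}=\int_Y\theta\,\delta_1\cdots\delta_h\,\delta,
$$
where $\theta$ does not depend on the $\delta_i$ or on $\delta$.
The virtual complex dimension over $Y$ is $m-1+h$, and so
$$
\theta\in H^{2e}(Y),\qquad e=a_1+\dots+a_h-(m-1).
$$
If $h=0$ and $m=1$, then $\theta=1$.
If $h=1$ and $a_1=m-1$, then $\theta=1/m!$, which is the corresponding invariant of $(\CP^1,\infty)$, see \cite{OP}.

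\subsection{Generating series of sections}
Let $(N,\Omega)=(M_j,\Omega_j)$ for some $j$, and put
$$
I(N):=\ker\big(H^\ast(N)\to H^\ast(G)\big),\qquad B(N):=\iota_{G\ast}H^\ast(G).
$$
Then $I(N)$ is an ideal, and it is the orthogonal complement of $B(N)$ for the Poincar\'e pairing.
Restriction to $G$ is surjective, so $\iota_{G\ast}$ identifies $H^\ast(F)$ with $B(N)=[G]\cdot H^\ast(N)$.
We have $[G]\cdot I(N)=0$.
Since $G$ has trivial normal bundle, $B(N)\subset I(N)$.
Equality holds for $N=M_0$.

\begin{lemma}\label{lem:vertical}
Consider an invariant of class $\beta$ of $N$, or of $(N,D)$ with $D\cap G=\emptyset$.
It vanishes if $G\cdot\beta<0$.
It also vanishes if $G\cdot\beta=0$, one insertion is from $B(N)$, and there is a contact point or a further insertion from $I(N)$.
\end{lemma}

\begin{proof}
Choose $J$ such that $G$ is $J$-holomorphic.
An irreducible curve in $G$ has degree zero on $G$.
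Any other irreducible curve has nonnegative degree on $G$, and positive degree if it meets $G$, by positivity of intersections (see e.g.\ \cite{CM}).
Hence a connected curve has $G\cdot\beta\geq0$, and if $G\cdot\beta=0$ and the curve meets $G$, then it lies in $G$.
Classes in $B(N)$ are supported on $G$, while classes in $I(N)$ are supported on a closed set disjoint from $G$.
The lemma follows from (GW1).
\end{proof}

Let $\Lambda$ be the Novikov field of series $\sum c_iT^{\lambda_i}$ with $c_i\in\Q$ and real exponents $\lambda_i\to\infty$.
The valuation $\val$ of a series is its smallest exponent, and $\val(0)=\infty$.
We fix an element
$$
b\in H^{\mathrm{even}}(F)\otimes\Lambda\subset B(N)\otimes\Lambda,
$$
the same for all $j$.
It will be chosen in Section \ref{subsec:key}.
Since $b$ is even, it does not affect any signs.

The \emph{type} of $\beta\in H_2(M_j,\Z)$ is the vector $d(\beta)\in\Z^j$ of its degrees on the pullbacks of $[E_1],\dots,[E_j]$.
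For $d\in\Z^j$ and a list $L$ of insertions \emph{from $I(N)$}, we define the \emph{absolute series}
$$
\Phi_d(L):=\sum_{G\cdot\beta=1,\ d(\beta)=d}\langle b,L\rangle_\beta\,T^{\Omega(\beta)}\ \in\Lambda.
$$
By (GW2),
\begin{equation}\label{eq:divisor}
\Phi_d([G],L)=\Phi_d(L).
\end{equation}

Call a hypersurface $D\subset N\setminus G$ \emph{admissible} if $[D]$ is a linear combination of $[G]$ and the pullbacks of $[E_1],\dots,[E_j]$.
Then $D\cdot\beta$ is the same for all $\beta$ in the above sum, and we denote it by $D\cdot d$.
For admissible $D$, a list $L$ of primary insertions from $I(N)$, and $\mu=((\mu_1,\delta_1),\dots,(\mu_l,\delta_l))$ with $\sum\mu_i=D\cdot d$, we define the \emph{relative series}
$$
\Psi_d(L\mid\mu):=\sum_{G\cdot\beta=1,\ d(\beta)=d}\langle b,L\mid\mu\rangle^{N,D}_\beta\,T^{\Omega(\beta)}\ \in\Lambda.
$$

By (GW1), the exponents of all absolute series lie in one subset of $\R$ that has only finitely many elements below any bound.
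The same holds for the relative series of $(N,D)$.
We may therefore define
$$
v(N):=\min\{\val\Phi_d(L)\mid d\in\Z^j,\ L\text{ primary}\}\ \in\R\cup\{\infty\}.
$$

\begin{lemma}\label{lem:reduction}
\begin{enumerate}[(1)]
\item Every absolute series, primary or not, has valuation at least $v(N)$.\label{item:desc}
\item Assume $v(N)<\infty$. Let $\alpha\in H^\ast(N)$ and $\gamma\in I(N)$ be homogeneous, and let $L$ be primary. Then the coefficients of $T^{v(N)}$ in $\Phi_d(\alpha[G],\gamma,L)$ and in $\Phi_d(\alpha\gamma,L)$ agree up to sign.\label{item:merge}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in I(N)$, and let $Q$ be a list that contains at least one insertion from $I(N)$.
Suppose $G\cdot\beta=1$.
By Lemma \ref{lem:vertical}, the nonzero terms of $\langle b,y\,\|\,Q\,;L\rangle_\beta$ have $G\cdot\beta_1=1$ and $G\cdot\beta_2=0$.
By the same lemma, the class
$$
u(\beta_2,L_2):=\sum_\nu\pm\langle e^\nu,Q,L_2\rangle_{\beta_2}\,e_\nu
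$$
is orthogonal to $B(N)$, and so it lies in $I(N)$.
Hence the sum of $\langle b,y\,\|\,Q\,;L\rangle_\beta T^{\Omega(\beta)}$ over all $\beta$ of type $d$ with $G\cdot\beta=1$ equals
\begin{equation}\label{eq:split}
\sum_{G\cdot\beta_2=0}\ \sum_{L=L_1\sqcup L_2}\pm T^{\Omega(\beta_2)}\,\Phi_{d-d(\beta_2)}\big(y,L_1,u(\beta_2,L_2)\big).
\end{equation}
This sum converges in $\Lambda$, and its nonzero terms have $\beta_2=0$ or $\Omega(\beta_2)>0$.

Take $y=[G]$ and $Q=\tau_a(z)$ with $z\in I(N)$.
By (\ref{eq:TRR}) and (\ref{eq:divisor}), the sum (\ref{eq:split}) equals $\Phi_d(\tau_{a+1}(z),L)$.
Item (\ref{item:desc}) follows by induction on the sum of the descendant indices.

For item (\ref{item:merge}), we use (\ref{eq:WDVV}) in the form
$$
\langle b,[G]\,\|\,\alpha,\gamma\,;L\rangle_\beta=\pm\langle b,\gamma\,\|\,\alpha,[G]\,;L\rangle_\beta
$$
and apply (\ref{eq:split}) to both sides.
Only $\beta_2=0$ contributes to the coefficient of $T^{v(N)}$, and then $L_2$ is empty.
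The resulting terms are $\pm\Phi_d([G],L,\alpha\gamma)$ and $\pm\Phi_d(\gamma,L,\alpha[G])$.
We conclude by (\ref{eq:divisor}).
\end{proof}

\subsection{Comparison with relative series}
We apply (GW3) to $N=M_j$ in two cases: either $Y$ is the centre of $p_{j+1}$ and $(N',E)=(M_{j+1},E_{j+1})$, or $Y$ is an admissible hypersurface and $(N',E)=(N,Y)$.
In the second case, we call a tree \emph{principal} if it has only one $N'$-vertex and the classes of all $P$-vertices are multiples of the fibre.
Each $P$-vertex of a principal tree lies on exactly one edge, and we call it a \emph{leaf}.

\begin{lemma}\label{lem:expansion}
In both cases, (GW3) expresses a series
$$
\Phi_d\big(\gamma_1,\dots,\gamma_k,\tau_{a_1}(\iota_{Y\ast}\delta_1),\dots,\tau_{a_h}(\iota_{Y\ast}\delta_h)\big)
$$
as a convergent sum of terms $c\,T^\lambda\,\Psi_{d'}(L\mid\mu)$, where $c\in\Q$ and $\Psi_{d'}$ is a relative series of $(N',E)$.
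If $Y$ is an admissible hypersurface, then principal trees give terms with $\lambda=0$ and $d'=d$, and all other trees give terms with $\lambda>0$.
\end{lemma}

\begin{proof}
Consider a tree with nonzero contribution to a class $\beta$ with $G\cdot\beta=1$.
The $P$-vertices have degree zero on $G$, because $Y\cap G=\emptyset$.
By Lemma \ref{lem:vertical}, exactly one $N'$-vertex, the \emph{root}, has degree one on $G$, and the others have degree zero.
The insertion $b$ is not on a $P$-vertex, since $b|_Y=0$.
An $N'$-vertex other than the root has a contact point, so it cannot carry $b$ by Lemma \ref{lem:vertical}.
Thus $b$ is on the root.
The other insertions on the root are classes $p^\ast\gamma_i\in I(N')$.

Let $\beta_0$ be the class of the root.
Fix the type $d'$ of $\beta_0$ and all other data of the tree.
This determines the type of $\beta$, the combinatorial factor and the invariants at the other vertices.
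It also determines $\lambda:=\Omega(\beta)-\Omega'(\beta_0)$, where $\Omega'$ is the symplectic form of $N'$, because $[\Omega']-p^\ast[\Omega]$ is a multiple of $[E]$.
Summing over $\beta_0$ therefore gives terms of the stated form.
Convergence follows from the finiteness statement in (GW3).

If $Y$ is a hypersurface, then $\Omega'=\Omega$, and $\lambda$ is the sum of the areas of the images in $N$ of the classes of all vertices other than the root.
The class of such an $N'$-vertex is nonzero, so it has positive area.
The last assertion now follows from (GW4).
\end{proof}

\begin{lemma}\label{lem:relative}
Let $D\subset N$ be admissible.
Then every relative series of $(N,D)$ has valuation at least $v(N)$.
\end{lemma}

\begin{proof}
Suppose that the smallest valuation $w$ of a relative series satisfies $w<v(N)$, and fix a type $d$ for which it is attained.
We use only homogeneous classes, and call a pair $(\mu_i,\delta_i)$ \emph{trivial} if $\mu_i=1$ and $\delta_i\in H^0(D)$.
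Among the series
$$
\Psi=\Psi_d\big(\gamma_1,\dots,\gamma_k\mid(\mu_1,\delta_1),\dots,(\mu_l,\delta_l)\big)
$$
of valuation $w$, choose one with $k$ minimal, then with $l\leq D\cdot d$ maximal, and then with the number $h$ of nontrivial pairs minimal.
We may assume that the nontrivial pairs come first and that the others equal $(1,1)$.
Consider
$$
\Phi:=\Phi_d\big(\gamma_1,\dots,\gamma_k,\tau_{\mu_1-1}(\iota_{D\ast}\delta_1),\dots,\tau_{\mu_h-1}(\iota_{D\ast}\delta_h)\big).
$$
The coefficient of $T^w$ in $\Phi$ is zero by Lemma \ref{lem:reduction}(\ref{item:desc}).
We compute it again with Lemma \ref{lem:expansion}.

By minimality of $w$, a tree that contributes is principal.
By minimality of $k$, all $\gamma_i$ are on its root.
Suppose that it has $l'$ leaves.
Consider a leaf with contact order $m$ that carries the insertions indexed by $A\subset\{1,\dots,h\}$.
By (GW4), it imposes the pair $(m,\pm\theta\prod_{i\in A}\delta_i)$ on the root, and since $\theta\neq0$, we have
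\begin{equation}\label{eq:leaf}
m-1\leq\sum_{i\in A}(\mu_i-1).
\end{equation}
Summing over the leaves gives $D\cdot d-l'\leq D\cdot d-l$.
By maximality of $l$, we get $l'=l$, and (\ref{eq:leaf}) is an equality for every leaf.

A leaf with $A=\emptyset$ imposes a trivial pair.
By minimality of $h$, at least $h$ leaves have $A\neq\emptyset$.
So each nonempty $A$ consists of one index $i$, and then $m=\mu_i$ and $\theta=1/\mu_i!$.
There is exactly one such tree.
Its contribution to $\Phi$ is
$$
\pm\frac1{(l-h)!}\prod_{i=1}^h\frac1{(\mu_i-1)!}\cdot\Psi .
$$
The coefficient of $T^w$ in $\Phi$ is therefore nonzero, a contradiction.
\end{proof}

\begin{corollary}\label{cor:consequences}
\begin{enumerate}[(1)]
\item If $v(M_{j+1})=\infty$, then $v(M_j)=\infty$.\label{item:down}
\item Let $\Phi_d(L)$ be a primary series of valuation $v(N)<\infty$, and let $D\subset N$ be admissible. Then $D\cdot d\geq0$. If some insertion in $L$ lies in $\iota_{D\ast}H^\ast(D)$, then $D\cdot d>0$.\label{item:positive}
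\end{enumerate}
\end{corollary}

\begin{proof}
If $v(M_{j+1})=\infty$, then all relative series of $(M_{j+1},E_{j+1})$ vanish by Lemma \ref{lem:relative}.
Item (\ref{item:down}) follows from the first case of Lemma \ref{lem:expansion}.

For item (\ref{item:positive}), expand $\Phi_d(L)$ by Lemma \ref{lem:expansion} with $Y=D$.
By Lemma \ref{lem:relative}, the trees that are not principal give terms of valuation greater than $v(N)$.
So a principal tree must occur.
The contact orders of its leaves add up to $D\cdot d$, whence $D\cdot d\geq0$.
If $L$ contains an insertion $\iota_{D\ast}\delta$, we apply (GW3) with this insertion on a $P$-vertex.
Then the principal tree has at least one leaf, and so $D\cdot d>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{subsec:key}
Suppose that $D_0,\dots,D_r$ exist, and put $N:=M_r$.

The kernel of $p_{j\ast}:H^\ast(M_j)\to H^\ast(M_{j-1})$ lies in $\iota_{E_j\ast}H^\ast(E_j)$, by the formula for the cohomology of a blow-up.
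By (\ref{item:a}), for $j\geq1$ the class $[D_j]$ is therefore the pullback of $[E_j]$ plus a linear combination of the pullbacks of the $[E_i]$ with $i>j$.
Together with (\ref{item:b}), this shows that $D_0,\dots,D_r$ are admissible.
It also shows that $d=0$ if $D_j\cdot d=0$ for all $j\geq1$.

We claim that
\begin{equation}\label{eq:span}
I(N)=B(N)+\sum_{j=1}^r\iota_{D_j\ast}H^\ast(D_j).
\end{equation}
The right hand side is contained in $I(N)$.
Conversely, let $\gamma\in I(N)$.
Its pushforward to $M_0$ lies in $I(M_0)=B(M_0)$, so after subtracting an element of $B(N)$ we may assume that this pushforward is zero.
If the pushforward of $\gamma$ to $M_{j-1}$ is zero, then its pushforward to $M_j$ comes from $E_j$.
The map $D_j\to E_j$ has degree one, and so it is surjective on homology.
After subtracting an element of $\iota_{D_j\ast}H^\ast(D_j)$, the pushforward to $M_j$ is thus zero.
Induction on $j$ proves (\ref{eq:span}).

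We now choose $b$.
Let $B'\subset B(N)$ correspond to the classes on $F$ of degree less than $\dim_\R F$, so that $B(N)=B'\oplus\Q\cdot[\mathrm{pt}]$.
Consider the conditions
\begin{equation}\label{eq:b}
\Phi_0(\gamma)=0\quad\text{on $N$, for all }\gamma\in B'.
\end{equation}
They are $\Lambda$-linear in $b$, and for odd $\gamma$ they hold for degree reasons.
So they amount to $\dim H^{\mathrm{even}}(F)-1$ linear equations on $H^{\mathrm{even}}(F)\otimes\Lambda$.
We let $b$ be a \emph{nonzero} solution.

\smallskip\noindent\textbf{Step 1.} $v(N)=\infty$.

Otherwise, there is a primary series $\Phi_d(\gamma_1,\dots,\gamma_k)$ of valuation $v(N)<\infty$, with homogeneous insertions.
By (\ref{eq:divisor}) there is one with $k\geq1$, and we take $k\geq1$ minimal.
Corollary \ref{cor:consequences}(\ref{item:positive}) gives $D_j\cdot d\geq0$ for all $j\geq0$.
By (\ref{item:b}),
$$
1=D_0\cdot d+\sum_{j=1}^rm_j\,(D_j\cdot d).
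$$
Since $m_j\geq2$, we get $D_j\cdot d=0$ for all $j\geq1$, and so $d=0$.

By Corollary \ref{cor:consequences}(\ref{item:positive}) again, a primary series of type $0$ with an insertion from $\iota_{D_j\ast}H^\ast(D_j)$, $j\geq1$, has valuation greater than $v(N)$.
The class of a point lies in $\iota_{D_1\ast}H^\ast(D_1)$; here we use $r\geq1$.
By (\ref{eq:span}), we may therefore assume that $\gamma_1\in B'$.
If $k=1$, this contradicts (\ref{eq:b}).
If $k\geq2$, write $\gamma_1=\alpha[G]$.
Then $\Phi_0(\alpha\gamma_2,\gamma_3,\dots,\gamma_k)$ has valuation $v(N)$ by Lemma \ref{lem:reduction}(\ref{item:merge}), which contradicts the minimality of $k$.

\smallskip\noindent\textbf{Step 2.} $v(M_0)<\infty$.

We compute the invariants of $M_0$ with a product almost complex structure.
A class of degree one on $G$ that is represented by a curve has the form $[S^2]+\beta'$, where $\beta'\in H_2(F,\Z)$ is zero or satisfies $\kappa_F(\beta')>0$.
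Its $\Omega_0$-area is $c+\kappa_F(\beta')$.
The curves of class $[S^2]$ are the spheres $\{x\}\times S^2$, and they are regular.
Hence
$$
\langle\iota_{G\ast}x,\iota_{G\ast}y\rangle_{[S^2]}=\int_Fxy\qquad\text{for }x,y\in H^\ast(F).
$$
Let $b_0T^{\lambda}$ be the leading term of $b$, and choose $y$ with $\int_Fb_0y\neq0$.
Then the coefficient of $T^{\lambda+c}$ in the series $\Phi(\iota_{G\ast}y)$ of $M_0$ is nonzero.

\smallskip
Steps 1 and 2 contradict Corollary \ref{cor:consequences}(\ref{item:down}).
This proves Proposition \ref{prop:key}.\qed

\section{Proof of Theorem \texorpdfstring{\ref{thm:Rouche}}{1.5}}

We may assume that $W$ is connected, of real dimension $2n$.
The map $\pi$ is a proper submersion, hence a fibre bundle over $\Delta_R$.
Its fibre $F:=\pi^{-1}(0)$ is closed and connected, and $\kappa_F:=\kappa|_F$ is symplectic.
Choose $0<R_1<R_2<R$ such that $|f-\pi|<|\pi|$ outside $K:=\{|\pi|\leq R_1\}$.
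Then $f^{-1}(0)\subset K$.
The set $Z$ is compact, and it consists of the critical points of $f$ on $f^{-1}(0)$.

\subsection{Compactification}
Symplectic parallel transport along rays identifies $W$ with $F\times\Delta_R$ in such a way that $\kappa$ restricts to $\kappa_F$ on every fibre.
Thus $\kappa=\kappa_F+d\lambda$ for a one-form $\lambda$ such that $d\lambda$ vanishes on the fibres.
Let $\chi$ be a function with compact support in $\Delta_R$ that equals one for $|z|\leq R_2$.
Then
$$
\Theta:=\kappa_F+d(\chi\lambda)
$$
is a closed form on $M_0:=F\times S^2$, where $S^2=\C\cup\{\infty\}$, and it restricts to $\kappa_F$ on every fibre.
Let $\sigma\geq0$ be a two-form on $S^2$ that vanishes near $\{|z|\leq R_1\}$ and is positive on $S^2\setminus\Delta_{R_2}$.
For $C>0$,
$$
(\Theta+C\sigma)^n=\Theta^n+nC\,\kappa_F^{n-1}\wedge\sigma.
$$
Over $\Delta_{R_2}$ we have $\Theta^n=\kappa^n$, which is positive for the product orientation because $d\pi$ is positive.
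So $\Omega_0:=\Theta+C\sigma$ is symplectic for large $C$, and it equals $\kappa$ near $K$.
We can join $\Omega_0$ to a product form by first adding a large multiple of an area form of $S^2$ and then scaling $\chi\lambda$ to zero.
Hence $(M_0,\Omega_0)$ and $G=F\times\{\infty\}$ are as in Section \ref{sec:GW}.

Let $u$ be the standard generator of $H^2(\C,\C\setminus\{0\})$.
The linear homotopy from $f$ to $\pi$ has no zeros outside $K$.
So $f^\ast u=\pi^\ast u$ in $H^2(W,W\setminus K)=H^2(M_0,M_0\setminus K)$, and therefore
\begin{equation}\label{eq:class}
f^\ast u=[G]\in H^2(M_0).
\end{equation}

\subsection{Resolution}
The interior of $f^{-1}(0)$ lies in $Z$, so it is closed by the identity theorem.
As $W$ is connected and not compact, this interior is empty.
Thus $f$ defines a divisor near $Z$, which is smooth and reduced outside $Z$.

By embedded resolution of singularities \cite{BM}, there is a finite sequence of blow-ups $p:M_r\to M_0$ along compact connected complex submanifolds of complex codimension at least two, all lying over $Z$, such that the divisor of $f\circ p$ has simple normal crossings near $p^{-1}(Z)$.
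Each blow-up takes place in a region where the symplectic form is K\"ahler.
We equip it with the usual form of a small blow-up, which is K\"ahler over that region and unchanged outside a small neighbourhood of the centre.

The zero set of $f\circ p$ is now a finite union of hypersurfaces $D_i\subset M_r\setminus G$.
Indeed, its components are complex submanifolds in the K\"ahler region, and elsewhere they are symplectic because $df$ is positive.
Let $m_i\geq1$ be the multiplicity of $f\circ p$ along $D_i$.
Positivity of $df$ also shows that $f$ induces the symplectic coorientation, so (\ref{eq:class}) gives
\begin{equation}\label{eq:sum}
[G]=\sum_im_i[D_i]\in H^2(M_r).
\end{equation}

Since $H_{2n-2}(M_0\setminus G,\Z)$ is generated by the fibre, $p_\ast[D_i]=k_i[G]$ for an integer $k_i$.
If $D_i$ is exceptional, then $k_i=0$.
Otherwise $\int_{D_i}p^\ast\Omega_0^{n-1}>0$, and so $k_i\geq1$.
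By (\ref{eq:sum}), $\sum m_ik_i=1$.
Hence exactly one component $D_0$ is not exceptional, and $m_0=1$.

The remaining components $D_1,\dots,D_r$ are the strict transforms of $E_1,\dots,E_r$.
They map into $Z$, so $d(f\circ p)$ vanishes along them, and $m_j\geq2$ for $j\geq1$.
Proposition \ref{prop:key} now forces $r=0$.
So the divisor of $f$ is the smooth hypersurface $D_0$ with multiplicity one, that is, $Z=\emptyset$.\qed

\section{Proof of Theorems \texorpdfstring{\ref{thm:main} and \ref{thm:deformation}}{1.1 and 1.3}}

\subsection{Preliminaries}
We write $Z(\omega)$ for the zero set of a one-form $\omega$.
The following two lemmas are standard.

\begin{lemma}\label{lem:cutoff}
Let $U$ be an open neighbourhood of a compact subset $Z$ of a closed manifold $X$, and let $H$ be the kernel of $H^1(X,\C)\to H^1(U,\C)$.
Then $H$ is defined over $\Q$.
Moreover, there are an open neighbourhood $U'$ of $Z$ and a linear map $\rho$ from $H$ to closed one-forms on $X$, such that $\rho(h)$ represents $h$ and vanishes on $U'$.
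\end{lemma}

\begin{proof}
The space $H$ is the annihilator of the image of $H_1(U,\Z)$, so it is defined over $\Q$.
Represent a basis of $H$ by closed forms $\alpha_i$, and write $\alpha_i|_U=dg_i$.
Define $\rho$ by the forms $\alpha_i-d(\chi g_i)$, where $\chi$ has compact support in $U$ and equals one near $Z$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $X$ be a compact connected K\"ahler manifold.
For almost all $\omega\in H^0(X,\Omega^1_X)$, the set $Z(\omega)$ has a neighbourhood $U$ such that $H^1(X,\C)\to H^1(U,\C)$ is zero.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_q$ be a basis of $H^0(X,\Omega_X^1)$, and consider the one-form $\vartheta=\sum\lambda_i\omega_i$ on $X\times\C^q$.
Stratify the analytic set $Z(\vartheta)$ by complex submanifolds.
The form $d\vartheta=\sum d\lambda_i\wedge\omega_i$ vanishes on each stratum.
By Sard's theorem, almost every $\lambda\in\C^q$ is a regular value of the projection of each stratum to $\C^q$.
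Fix such a $\lambda$ and put $\omega=\sum\lambda_i\omega_i$.

Let $v$ be tangent to the fibre of a stratum over $\lambda$.
Then $\sum\omega_i(v)\,d\lambda_i$ vanishes on the tangent space of the stratum, where the $d\lambda_i$ are linearly independent.
So $\omega_i(v)=0$ for all $i$.
The Albanese map $a:X\to\Alb(X)$ is thus locally constant on these fibres, whose union is $Z(\omega)$.
The compact analytic set $a(Z(\omega))$ is therefore countable, hence finite.
Since $H^1(X,\C)=a^\ast H^1(\Alb(X),\C)$, we may take for $U$ the preimage of a disjoint union of balls.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $\omega$ has no zeros, then it is itself closed and positive everywhere.
Conversely, let $\eta=\omega+d\varphi$ be positive everywhere, and suppose that $\omega$ vanishes at a point $x$.
We may assume that $X$ is connected.

A holomorphic function is locally constant on its critical locus.
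Hence, near each point of $Z(\omega)$, the form $\omega$ has a unique primitive that vanishes on $Z(\omega)$.
These glue to a primitive on a neighbourhood $U$ of $Z(\omega)$.
In the notation of Lemma \ref{lem:cutoff}, we thus have $[\omega]\in H$.
There are arbitrarily small $h\in H$ such that $[\omega]+h$ has periods in $\Q+i\Q$.
For such $h$, put
$$
\omega':=\omega+\rho(h),\qquad\eta':=\eta+\rho(h).
$$
Then $\omega'=\omega$ on $U'$.
If $h$ is small enough, then $\eta'$ is positive everywhere and $\omega'$ is positive on the compact set $X\setminus U'$.
So $\omega'$ is positive outside $Z(\omega)$, and near $Z(\omega)$ it is holomorphic.

The group of periods $\Gamma\subset\C$ of $[\omega']=[\eta']$ is discrete.
Let $W\to X$ be the corresponding Galois cover with group $\Gamma$.
Let $f:W\to\C$ be the primitive of $\omega'$ that vanishes at a chosen lift of $x$, and put $\pi:=f+\varphi$.
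Then $d\pi=\eta'$ is positive.
The map $\pi$ is proper, because it is $\Gamma$-equivariant, $\Gamma$ is discrete and $X$ is compact.
As $f-\pi$ is bounded, Theorem \ref{thm:Rouche} applies with $R=\infty$.
It shows that $df$ is positive along $f^{-1}(0)$.
This contradicts $\omega'(x)=0$.\qed

\begin{proof}[Proof of Corollary \ref{cor:bundle}]
A holomorphic submersion is a fibre bundle with symplectic fibres.
If $b_1(X)=2$ and (A) holds, then the Albanese map is such a submersion onto an elliptic curve.
It remains to prove the converse implications.
Let $n=\dim_\C X$, and let $h:X\to C$ be a fibre bundle with symplectic fibres over a closed surface with area form $\sigma$.
Then $h^\ast\sigma\wedge\kappa^{n-1}$ has no zeros.

In item (\ref{item:b1}), it follows that $h^\ast:H^1(C,\C)\to H^1(X,\C)$ is injective, hence bijective.
A nonzero holomorphic one-form $\omega$ is thus cohomologous to $\eta=h^\ast\zeta$ for a translation invariant form $\zeta$.
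The form $i\eta\wedge\overline\eta\wedge\kappa^{n-1}$ is a constant multiple of $h^\ast\sigma\wedge\kappa^{n-1}$, and its integral equals $\int_Xi\omega\wedge\overline\omega\wedge\kappa^{n-1}>0$.
So $\eta$ is positive, and Theorem \ref{thm:main} applies.

In item (\ref{item:curve}), let $g:X\to C$ be holomorphic and homotopic to $h$.
Since $\int_Xg^\ast\sigma\wedge\kappa^{n-1}\geq0$, the form $h^\ast\sigma\wedge\kappa^{n-1}$ is a positive volume form.
Let $\pi:W\to\Delta_R$ be the base change of $h$ to the universal cover of $C$, where $R\in\{1,\infty\}$.
Lifting the homotopy gives a holomorphic lift $f:W\to\Delta_R$ of $g$, at bounded hyperbolic or Euclidean distance from $\pi$.
Hence $|f-\pi|<|\pi|$ outside a compact set.
By Theorem \ref{thm:Rouche}, $0$ is a regular value of $f$.
Any point of $C$ can be taken as the image of $0$, so $g$ is a submersion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deformation}}
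The spaces $H^0(X_s,\Omega^1_{X_s})$ have constant dimension $b_1/2$, so they form a vector bundle on $S$.
In particular, the set of $s\in S$ such that $X_s$ satisfies (A) is open.
We show that it is closed.

Let $s_i\to s$ be a convergent sequence such that each $X_{s_i}$ satisfies (A).
By a local $C^\infty$-trivialisation, we view the complex structures of the $X_{s_i}$ as complex structures $J_i$ on $X:=X_s$ that converge to the given one.
Let $\kappa$ be a K\"ahler form on $X$.
It tames $J_i$ for large $i$.
Choose $\omega$ and $U$ as in Lemma \ref{lem:generic}, and then $U'$ and $\rho$ as in Lemma \ref{lem:cutoff} with $Z=Z(\omega)$.
Note that $\rho$ is defined on all of $H^1(X,\C)$.

By the proper mapping theorem, the holomorphic one-forms on $X_{s_i}$ that have a zero form an analytic subset of $H^0(X_{s_i},\Omega^1_{X_{s_i}})$.
By (A), this subset is nowhere dense.
Hence there are closed $J_i$-holomorphic one-forms $\omega_i$ without zeros that converge uniformly to $\omega$.
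The closed forms
$$
\eta_i:=\omega_i+\rho\big([\omega]-[\omega_i]\big)
$$
represent $[\omega]$ and also converge uniformly to $\omega$.
For large $i$, the form $\eta_i$ is thus positive on the compact set $X\setminus U'$.
On $U'$ it equals $\omega_i$, which is positive because it has no zeros and $\kappa$ tames $J_i$.
By Theorem \ref{thm:main}, $\omega$ has no zeros, and so $X$ satisfies (A).\qed

\section{The projective case}

\subsection{Critical points persist}

\begin{lemma}\label{lem:persist}
Let $\mathcal W$ be a K\"ahler manifold and let $(f,t):\mathcal W\to\Delta_1\times\Delta_1$ be a proper holomorphic map such that $t$ is a submersion.
If $(f,t)$ is a submersion over the complement of the origin, then it is a submersion everywhere.
\end{lemma}

\begin{proof}
Let $W_\epsilon:=t^{-1}(\epsilon)$, and let $K\subset W_0$ be the compact set where $|f|\leq1/2$.
For small real $\epsilon>0$, the flow of a lift of $\partial/\partial\operatorname{Re}t$ gives an open embedding $\phi_\epsilon$ of a fixed neighbourhood of $K$ in $W_0$ into $W_\epsilon$.
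Put $\pi:=f\circ\phi_\epsilon$.
If $\epsilon$ is small enough, then on $K$ we have $|f-\pi|<1/10$, and the K\"ahler form of $W_0$ tames the complex structure pulled back from $W_\epsilon$.
As $f|_{W_\epsilon}$ is a submersion, $d\pi$ is positive on $K$.

The set $W:=\{x\in K\mid|\pi(x)|<1/4\}$ is open in $W_0$ and contains all zeros of $f|_{W_0}$.
The map $\pi:W\to\Delta_{1/4}$ is proper.
By Theorem \ref{thm:Rouche}, $0$ is a regular value of $f|_{W_0}$, which proves the lemma.
\end{proof}

For a morphism $g:X\to Y$ of smooth varieties, consider the set of critical covectors
$$
\Sigma(g):=\{(y,\xi)\in T^\ast Y\mid\xi\circ dg_x=0\text{ for some }x\in g^{-1}(y)\}.
$$
It is conic, and it is closed if $g$ is proper.
It lies in the zero section if and only if $g$ is smooth.
The Liouville form of $T^\ast Y$ pulls back to zero on the variety of pairs $(x,\xi)$ with $\xi\circ dg_x=0$.
By generic smoothness, $\Sigma(g)$ is therefore isotropic, and so $\dim\Sigma(g)\leq\dim Y$.

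\begin{proposition}\label{prop:pure}
Let $g:X\to Y$ be a projective morphism of smooth connected quasi-projective varieties.
Then every irreducible component of $\Sigma(g)$ has dimension $\dim Y$.
\end{proposition}

\begin{remark}\label{rem:MS}
Equivalently, $\Sigma(g)$ is a union of conormal varieties.
This description is stated in \cite[Theorem C]{MS}, and we do not claim the statement as new.
We include a proof because, unlike isotropy, the lower bound on the dimension is not local on $X$.
For the flat surjection $\C^3\to\C^2$, $(x,y,t)\mapsto(t^2x+y^2,t)$, the set $\Sigma(g)$ is the union of the zero section and one line over the origin.
This map also shows that properness is needed in Lemma \ref{lem:persist}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:pure}]
After compactifying $g$, we may assume that $X$ and $Y$ are projective.
Let $m=\dim Y$, and suppose that $\Sigma_1$ is a component of $\Sigma(g)$ of dimension less than $m$.
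The conormal variety of $g(X)$ lies in $\Sigma(g)$, has dimension $m$, and contains the intersection of $\Sigma(g)$ with the zero section.
So $\Sigma_1$ does not lie in the zero section.
Let $\Sigma^+$ be the union of $\Sigma(g)$ and the zero section, and choose $(y,\xi)\in\Sigma_1$ on no other component of $\Sigma^+$.

Let $V$ be the space of sections of a line bundle on $Y$ which is so ample that $V$ separates $1$-jets at any two distinct points.
Call $h\in V$ \emph{critical at} $y'\in Y$ if $h(y')=0$ and $dh(y')\in\Sigma^+$.
For a component $\Sigma'$ of $\Sigma^+$, the pairs $(y',h)$ with $h(y')=0$ and $dh(y')\in\Sigma'$ form a closed subset of $Y\times V$ of dimension
$$
\dim V-(m+1)+\dim\Sigma'\leq\dim V-1.
$$
Its image $V(\Sigma')\subset V$ is closed, and $V(\Sigma_1)$ has codimension at least two.

Let $h$ be general among the sections with $h(y)=0$ and $dh(y)=\xi$ in a fixed local trivialisation.
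The same dimension count in this affine space, with $y'\neq y$, shows that $h$ is critical only at $y$.
So $h\notin V(\Sigma')$ for $\Sigma'\neq\Sigma_1$.
Hence, for general $h',h''\in V$, we have $h'(y)\neq0$, and $h+sh'+th''$ is nowhere critical for all small $(s,t)\neq(0,0)$.
For small $\epsilon>0$, put
$$
\mathcal W:=\{(x,s,t)\in X\times\Delta_\epsilon\times\Delta_\epsilon\mid(h+sh'+th'')(g(x))=0\}.
$$
At a point $(x,0,0)\in\mathcal W$, the derivative of the equation with respect to $x$ is nonzero if $g(x)\neq y$, and the derivative with respect to $s$ is nonzero if $g(x)=y$.
So for small $\epsilon$, $\mathcal W$ is a K\"ahler manifold on which $t$ is a submersion.
The proper map $(s,t)$ is a submersion exactly where the derivative of the equation with respect to $x$ is nonzero.
This holds over the complement of the origin.
It fails at some point over the origin, because $(y,\xi)\in\Sigma(g)$.
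This contradicts Lemma \ref{lem:persist}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:projective}}
Let $g:\mathcal X\to\mathcal Y$ be a morphism over $S$, and let $m=\dim Y_s$.
Since $\mathcal X\to S$ is smooth, the closed conic set $\Sigma(g)$ meets the kernel of $T^\ast\mathcal Y\to T^\ast(\mathcal Y/S)$ only in the zero section.
So it maps finitely onto a closed conic subset $\Sigma\subset T^\ast(\mathcal Y/S)$.

The fibre of $\Sigma$ over $s\in S$ is $\Sigma(g_s)$.
Indeed, if a covector on $Y_s$ pulls back to zero at $x\in X_s$, then any lift to $\mathcal Y$ pulls back at $x$ to a covector coming from $S$, which can be subtracted from the lift.
By Proposition \ref{prop:pure}, every component of $\Sigma$ has dimension $m+1$, while the fibres have dimension at most $m$.
Hence \emph{every component of $\Sigma$ dominates $S$}.

Suppose that some $g_s$ is not smooth.
Then some component of $\Sigma$ does not lie in the zero section.
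Its projectivisation is proper and dominant over $S$, hence surjective.
So no $g_s$ is smooth, which proves item (\ref{item:smooth}).

For item (\ref{item:number}), we may assume after a finite base change that $\mathcal X\to S$ has a section.
Let $g:\mathcal X\to\mathcal Y$ be the relative Albanese morphism.
Then $T^\ast(\mathcal Y/S)=\mathcal Y\times_S\mathcal E$, where $\mathcal E$ is the vector bundle with fibres $H^0(X_s,\Omega^1_{X_s})$.
The image $\mathcal V\subset\mathcal E$ of $\Sigma$ is closed and conic, and $\mathcal V_s$ is the set of holomorphic one-forms on $X_s$ that have a zero.
Every component of $\mathcal V$ dominates the curve $S$ and so contains the zero section.
Hence $\dim\mathcal V_s$ does not depend on $s$.
The number in item (\ref{item:number}) is the largest dimension of a linear subspace of $\mathcal E_s$ that meets the cone $\mathcal V_s$ only in the origin.
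This is the codimension of $\mathcal V_s$, which concludes the proof.\qed

\end{document}
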